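# Real observations of complex Hénon maps: entropy, C¹ rigidity and real multipliers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three theorems for all polynomial automorphisms of $\mathbb C^2$ of positive entropy. A single real $C^1$ observable sees the full entropy, unless it is degenerate in an explicit way. Two $C^1$-conjugate maps are polynomially conjugate up to complex conjugation, which solves a problem of Friedland and Milnor. A map with real unstable multipliers is conjugate to a real map of maximal entropy, which answers a question of Cantat and Dujardin. The main tool is an algebraicity theorem for functions that are holomorphic along one stable and one unstable manifold.

## 1. Introduction

Let $f$ be a holomorphic map with a compact invariant set $K$, and let $\varphi$ be a real function. Put $\Phi(z)=(\varphi(f^nz))_{n\ge0}$. The shift on $\Phi(K)$ is the *reduced system*. Does it retain the entropy of $f$? Does it determine $f$?

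Takens' theorem [Ta] concerns generic smooth pairs $(f,\varphi)$. It says nothing about a given holomorphic map, and it recovers $f$ only up to a smooth change of coordinates. In dimension one, the entropy question was answered for polynomials and $\varphi=\operatorname{Re}z$ by Fornæss–Peters [FP] and Boc Thaler [Bo]. Boc Thaler and Kuzman [BK] answered it for rational maps and the distance to the origin. These proofs count the points in the fibres of one explicit observable.

We treat arbitrary observables in dimension two. A *Hénon map* means any polynomial automorphism $f$ of $\mathbb C^2$ of positive entropy $\log d$. Let $K$ be the set of points with bounded orbit, $m$ the measure of maximal entropy, and $J^*=\operatorname{supp}m$.

Say that $f$ is *of real type* if, in suitable polynomial coordinates, it has real coefficients and $J^*\subset\mathbb R^2$. In that case let $\Sigma$ be this real plane. Otherwise let $\Sigma=\mathbb C^2$.

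**Theorem A.** *Let $f$ be a Hénon map and $\varphi$ a real $C^1$ function near $K$. Suppose that $d\varphi|_{T\Sigma}\ne0$ at some point of $J^*$. Then the reduced system has entropy $\log d$, and $\Phi_*m$ is its unique measure of maximal entropy.*

*If $\varphi$ is real-analytic on $\mathbb C^2$, this conclusion holds if and only if $\varphi$ is non-constant on $\Sigma$.*

The next theorem removes the ambiguity in a smooth reconstruction.

**Theorem B.** *Let $f,g$ be Hénon maps and $h:K_f\to K_g$ a topological conjugacy. Suppose that at one saddle periodic point $p$,*
$$h(z)=h(p)+T(z-p)+o(|z-p|)$$
*with $T$ invertible and $\mathbb R$-linear. Then $h$ agrees on $J_f^*$ with a global conjugacy that is a polynomial automorphism, possibly composed with complex conjugation.*

*In particular, if $f$ and $g$ are $C^1$-conjugate, then $f$ is polynomially conjugate to $g$ or $\bar g$.*

**Corollary.** *Let $f,g$ be Hénon maps with $C^1$ observables whose maps $\Phi_f,\Phi_g$ are injective and have the same image. Suppose that the differentials of the observations span the real cotangent space at some saddle of $f$ and at the corresponding point of $K_g$. Then $f$ is polynomially conjugate to $g$ or $\bar g$.*

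The exceptional maps in Theorem A are characterized as follows.

**Theorem C.** *For a Hénon map the following are equivalent.*

1. *The unstable multipliers of all saddle periodic points are real.*
2. *For some saddle $p$, the boundary of $K\cap W^u(p)$ in $W^u(p)\simeq\mathbb C$ lies in a line.*
3. *The map is of real type.*
4. *Some non-zero real-analytic function on $\mathbb C^2$ vanishes on a set of positive $m$-measure.*

**Previous results.** Friedland and Milnor raised the $C^1$ rigidity problem and solved it in degree $2$ [FM, Thm 7.5]. Cantat and Dujardin proved rigidity for holomorphic conjugacies [CD1], and for global real-analytic conjugacies when some saddle has two non-real eigenvalues [CD2].

The best general $C^1$ result was finiteness of the conjugacy class, for fixed degree in the case of one Hénon factor and for fixed multidegree and multi-Jacobian otherwise [CD3]. That paper also shows that a generic map with one factor is determined by its multipliers.

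Theorem C answers all three parts of [CD2, Question 2.15] affirmatively. It is the two-dimensional counterpart of the theorem of Eremenko and van Strien [EvS], and of the lemma in [BK] on measures charging analytic curves.

**Method.** Section 3 proves the algebraicity theorem. It combines interpolation in the spirit of Bernstein, Siciak and Journé, a uniqueness theorem of Dinh and Sibony, and Siegel's dimension count. Section 4 uses it to prove a non-linearity theorem. Expanding along homoclinic orbits is an idea from [EvS], developed in [JX, CD2]. Zooming in at one point of differentiability goes back to Sullivan and Tukia.

## 2. Preliminaries

We may assume that $f$ is a composition of maps $(X,Y)\mapsto(aY+P(X),X)$ [FM]. Fix a saddle $p$. Passing to an iterate does not change $K$, $J^*$ or $m$, so assume $f(p)=p$.

Let $|\mu|<1<|\lambda|$ be the eigenvalues. Parametrize $W^u(p)$ and $W^s(p)$ by injective entire immersions $\psi,\chi$ with
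$$f\psi(\zeta)=\psi(\lambda\zeta),\qquad f\chi(\zeta)=\chi(\mu\zeta).$$
Put $Z^u=\psi^{-1}(K)$ and $Z^s=\chi^{-1}(K)$.

Let $H$ be the set of transverse homoclinic points of $p$. Write $z=\psi(\xi(z))=\chi(\eta(z))$ for $z\in H$, and put $X^u=\xi(H)$ and $X^s=\eta(H)$. We use the following known facts, together with their versions for $f^{-1}$.

* **(F1)** [BS, DS] The Green functions $G^\pm\ge0$ are continuous and plurisubharmonic, and pluriharmonic where positive. They satisfy $G^\pm\circ f^{\pm1}=dG^\pm$ and $\max(G^+,G^-)=\log^+|z|+O(1)$. Their common zero set is $K$. No algebraic curve is invariant, so $W^u(p)$, $W^s(p)$ and $J^*$ are Zariski dense.
* **(F2)** [BLS; CD2, §2.1] The measure $m$ is mixing and hyperbolic, and is the unique measure of maximal entropy $\log d$. All saddles lie in $J^*$. The set $H$ is dense in $J^*$, and $X^u$ is dense in $\partial Z^u$.
* **(F3)** [DS] The current $T^-=dd^cG^-$ is the only positive $dd^c$-closed $(1,1)$-current of mass one on $\mathbb P^2$ supported in the closure of $\{G^-=0\}$.
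* **(F4)** [CD2], extending [Br]: a Hénon map preserves no holomorphic foliation of $\mathbb C^2$, even with singularities.
* **(F5)** [CD2, Prop. 2.2 and Thm C] If $\partial Z^u$ lies in a line, it is totally disconnected. Hence $Z^u=\partial Z^u$ in that case.

Put $u=G^+\circ\psi$. Then $Z^u=\{u=0\}$, $u(\lambda\zeta)=d\,u(\zeta)$ and $\log^+|\psi|=u+O(1)$.

Let $\omega$ be the constant holomorphic area form with $\omega(\psi'(0),\chi'(0))=1$. The central invariant is
$$D(z)=\omega\big(\psi'(\xi(z)),\chi'(\eta(z))\big)\in\mathbb C^*,\qquad z\in H.$$
Since $f$ has Jacobian $\lambda\mu$, we have $D\circ f=D$. Replacing $f$ by $f^{-1}$ exchanges stable and unstable objects and preserves $D$. This is what "by symmetry" means below.

### Charts

Call a chart $(x,y)$ at $p$ *adapted* if $\psi(\zeta)=(\zeta,0)$, $\chi(\zeta)=(0,\zeta)$, $\omega=dx\wedge dy$, and
$$f(x,y)=(\lambda x(1+r_1),\ \mu y(1+r_2)),\qquad r_1,r_2=O(xy).$$

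**Lemma 2.1.** *One of the following holds.*

* **(L)** *For every $n$, some adapted chart has $r_1,r_2=O((xy)^n)$.*
* **(R)** *There are $i,j\ge1$ with $\lambda^i\mu^j=1$, and $\kappa\ne0$, such that for every $n$ some adapted chart has*
$$r_1=\kappa x^iy^j(1+O(xy))+O((xy)^n),\qquad r_2=O(x^iy^j)+O((xy)^n).$$

*Proof.* Charts with all the required properties except the area condition are standard [DF]. In such a chart, invariance gives $\omega=\rho\,dx\wedge dy$ with $\rho=1+O(xy)$. Replacing $x$ by $\int_0^x\rho\,dx$ gives an adapted chart.

Now apply the Poincaré–Dulac procedure in powers of $xy$. At stage $k$ the leading error is a convergent sum of divergence-free fields $x^iy^j(c\,x\partial_x+c'y\partial_y)$ with $\min(i,j)=k$. Among these indices at most one divisor $\lambda^i\mu^j-1$ vanishes, and the others are bounded away from zero. So conjugation by the flow of a convergent divergence-free field removes the non-resonant terms.

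If no resonant term ever appears, we get (L). Otherwise the first one has $c\neq0$, because $(i+1)c+(j+1)c'=0$. All resonant monomials are powers of a single one, which gives (R). ∎

Write $\varepsilon=\lambda^{-N}$, $\delta=\mu^N$ and $\theta=\max(|\lambda|^{-1},|\mu|)$. An orbit $(x_k,y_k)_{0\le k\le N}$ that stays near $p$ has all products $x_ky_k$ exponentially small in $N$. Therefore $x_k\sim\lambda^kx_0$, $y_k\sim\mu^ky_0$ and $|x_ky_k|\le C\theta^N$. On a fixed small bidisc this gives
$$f^N(\varepsilon x,y)=(x(1+e_1),\ \delta y(1+e_2)),\qquad e_1,e_2\to0.\tag{1}$$
In case (L), $e_1,e_2=O(N\theta^{nN})$. In case (R) with $n$ large,
$$e_1=\kappa N\varepsilon^ix^iy^j+o(N\varepsilon^i),\qquad e_2=O(N\varepsilon^i).\tag{2}$$

### Concatenating homoclinic orbits

Let $H^s$ and $H^u$ be the points of $H$ on the $y$-axis and the $x$-axis of this bidisc. Every orbit in $H$ meets both sets.

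Take $A\in H^s$ and $B\in H^u$. Write the branch of $W^u(p)$ at $A$ as $y=\alpha(x)$, and the branch of $W^s(p)$ at $B$ as $x=\beta(y)$. By (1), the $N$-th image of the first branch contains a graph $y=\delta\eta(A)(1+o(1))$ passing near $B$.

So for large $N$ there is $z_N=z_N(A,B)\in H$ on the first branch, with $f^Nz_N$ on the second, such that $z_N\to A$ and $f^Nz_N\to B$. The $x$-component of $\psi'$ at $A$ is $D(A)$, and the $y$-component of $\chi'$ at $B$ is $D(B)$. Hence
$$\xi(z_N)-\xi(A)\sim\frac{\varepsilon\,\xi(B)}{D(A)},\qquad \eta(f^Nz_N)-\eta(B)\sim\frac{\delta\,\eta(A)}{D(B)}.\tag{3}$$

Call $X^u$ or $X^s$ *planar* if it spans $\mathbb C$ over $\mathbb R$. Since $\varepsilon\xi(B)\in X^u$ and $\delta\eta(A)\in X^s$, formula (3) shows:
$$\text{if }D\text{ takes a non-real value, then }X^u\text{ and }X^s\text{ are both planar.}\tag{4}$$

## 3. An algebraicity theorem

Put $\ell(\zeta)=\log(2+|\zeta|)$, $\Theta^u=u+\ell$ and $\Theta^s=G^-\circ\chi+\ell$. An entire function $w$ of the unstable parameter is *temperate* if $\log|w|\le C\Theta^u$. For the stable parameter use $\Theta^s$.

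Suppose that an entire vector-valued function satisfies
$$w(\lambda\zeta)=P_1(\psi(\zeta))\,w(\zeta)+P_2(\psi(\zeta))\tag{5}$$
with polynomial matrices $P_1,P_2$. Then it is temperate. Indeed, iterate (5) $O(\ell(\zeta))$ times from the unit disc and use $\sum_{k\ge0} u(\lambda^{-k}\zeta)\le2u(\zeta)$.

By Smale's theorem, some iterate $\tilde f$ has a hyperbolic set $\Lambda$ conjugate to the full shift on $\{0,1\}^{\mathbb Z}$, with $p$ coded by zeros. Fix such a set.

A pair of meromorphic functions $w^u=n^u/e^u$, $w^s=n^s/e^s$ on $\mathbb C$ is *admissible* if:

* $n^u,e^u,n^s,e^s$ are temperate;
* $w^u(0)=w^s(0)$, and $w^u(\xi(z))=w^s(\eta(z))$ for all $z\in H$;
* there are a constant $C$ and a neighbourhood $O$ of $p$ such that $|e^u(\zeta)|\ge(2+|\zeta|)^{-C}$ whenever $\psi(\zeta)\in O\cap W^u_{\rm loc}(q)$ with $q\in O\cap\Lambda\cap W^u(p)$, and the symmetric bound holds for $e^s$.

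The last condition is automatic when $e^u=e^s=1$.

**Theorem 3.1.** *Let $(w_k^u,w_k^s)$ be finitely many admissible pairs. Suppose that the field generated by the $w_k^u$ and the coordinates of $\psi$ is mapped onto itself by $\zeta\mapsto\lambda\zeta$. Then $w_k^u=R_k\circ\psi$ for rational functions $R_k$ on $\mathbb C^2$.*

### 3.1. A grid

For $i\in\{0,1\}^{\mathbb N}$, consider the point of $\Lambda$ whose future is zero and whose past is a fixed long block of zeros followed by $i$. It lies on $W^s_{\rm loc}(p)$. The local unstable manifolds of these points are disjoint graphs over a fixed disc, and they depend continuously on $i$. Define stable graphs symmetrically.

Push the unstable graphs forward, and the stable ones backward, by a high iterate of $\tilde f$. Then rescale $x$ and $y$ by fixed multiples of the corresponding $\varepsilon$ and $\delta$. By (1), for any large $R$ we obtain *leaves*
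$$U_i=\{y=U_i(x),\ |x|<4R\},\qquad S_j=\{x=S_j(y),\ |y|<4R\}$$
inside $O$, with $|U_i|,|S_j|\le\frac12$. They have the following properties.

**(G1)** There is $c>0$, independent of $R$, such that $|U_i-U_{i'}|\ge c^k$ on $|x|\le2R$ whenever $i,i'$ differ within the first $k$ places. The same holds for the $S_j$.

At $x=0$ this holds because $\tilde f$ is expansive and bi-Lipschitz on $\Lambda$, and linear on the axes. Harnack's inequality for $-\log|U_i-U_{i'}|$ extends it to $|x|\le 2R$.

**(G2)** Say that $i$ has *level $n$* if its entries after the $n$-th vanish. In that case $U_i\subset\psi(\{|\zeta|\le C_R^{n+1}\})$, and symmetrically for $S_i$.

Each $U_i$ meets each $S_j$ exactly once, transversally. For leaves of finite level, these *grid points* lie in $H\cup\{p\}$.

**Lemma 3.2.** *The following holds if $R$ is large enough. Let $w$ be a function on the union of the leaves of finite level that is holomorphic on each leaf. Suppose $|w|\le M_n$ on the leaves of level $n$, where $M_n$ increases at most exponentially. Then there is a unique holomorphic function $W$ on $\{|x|,|y|<2\}$ that equals $w$ on these leaves, and*
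$$|W|\le C_R\sum_{n\ge0}2^{-2^n}M_{n+1}.$$

*Proof.* In this proof $C$ is independent of $R$ and $n$. Let $N=2^n$, and put $P=\prod_i(y-U_i(x))$ and $Q=\prod_j(x-S_j(y))$, with products over level $n$. By (G1),
$$\prod_{i'\ne i}|U_i-U_{i'}|\ge\prod_{k=1}^nc^{k2^{n-k}}\ge c^{2N}.\tag{6}$$

Using divided differences, write
$$(P,Q)(z')-(P,Q)(z)=\mathcal M(z',z)(z'-z),$$
and put $\Delta=\det\mathcal M$. Then $\Delta$ vanishes at pairs of distinct grid points of level $n$, and $\Delta(z,z)=\operatorname{Jac}(P,Q)(z)$. Thus
$$W_n(z)=\sum_{z'}w(z')\frac{\Delta(z',z)}{\operatorname{Jac}(P,Q)(z')},$$
summed over the grid of level $n$, interpolates $w$ on that grid.

Along $U_i$ we have $dQ/dx=-\operatorname{Jac}(P,Q)/P_y$. By the residue theorem,
$$W_n(z)=-\sum_i\frac1{2\pi\sqrt{-1}}\oint_{U_i\cap\{|x'|=R\}}\frac{w(z')\Delta(z',z)}{P_y(z')Q(z')}\,dx'.$$
For $z,z'$ in the slab $\{|x|\le R,|y|\le2\}$, Cauchy's estimates give $|\Delta|\le(CR)^N$. On the contours, $|Q|\ge(R/2)^N$ and $|P_y|\ge c^{2N}$. Hence $|W_n|\le RC^NM_n$ on this slab. By symmetry the same bound holds on $\{|x|\le2,|y|\le R\}$.

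The difference $W_{n+1}-W_n$ has $N$ zeros with $|x|\le\frac12$ on each $U_i$ of level $n$. By Schwarz's lemma, it is at most $R(C/R)^NM_{n+1}$ on $U_i\cap\{|x|\le2\}$.

Now fix $|x|\le2$ and apply Hermite's interpolation formula in $y$, with nodes $U_i(x)$ and contour $|y|=R$. By (6) and the bound on the second slab, we get $|W_{n+1}-W_n|\le R(C/R)^NM_{n+1}$ on the whole bidisc of radius $2$, with a larger $C$.

Take $R\ge2C$. Then $W=\lim W_n$ exists and satisfies the stated bound. It agrees with $w$ at all grid points. The identity theorem gives agreement on the leaves, and also uniqueness. ∎

Fix such an $R$ and the grid.

### 3.2. Propagation of smallness

Let $\rho$ be the uniform Bernoulli measure on $\{0,1\}^{\mathbb N}$, and put
$$\Psi(x,y)=\int\log|x-S_j(y)|\,d\rho(j).$$
By (G1), the set of $j$ with $|x-S_j(y)|<c^k/2$ has measure at most $2^{-k}$. So $\Psi$ is continuous and plurisubharmonic.

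Take the maximum of $\Psi$ and a large multiple of $\log(|z-p|/r_0)$, with $r_0$ small. This extends $\Psi$ from a small ball about $p$ to a uniformly continuous plurisubharmonic function on $\mathbb C^2$ of logarithmic growth. Let $0\le\sigma\le1$ be a smooth cutoff with $\sigma(p)=1$, supported in that ball and in the unit bidisc of the grid. Define
$$\nu=(\sigma\circ\psi)\,dd^c(\Psi\circ\psi),\qquad E=\operatorname{supp}\nu\subset\mathbb C.$$

**(G3)** Every point of $E$ is a limit of parameters at which $\psi$ crosses a leaf $S_j$ of finite level transversally, inside the unit bidisc.

To see this, note that only countably many leaves can contain an open piece of $\psi$. So $\nu$ is carried by isolated intersections with leaves $S_j$. Near such an intersection, choose a local parameter $t$ with $(x-S_j(y))\circ\psi=t^k$. Let $j'\to j$, with $j'\ne j$ of finite level. The function $(S_{j'}(y)-S_j(y))\circ\psi$ is small and nowhere zero, so it equals $r(t)^k$ with $r$ small. The solution of $t=r(t)$ is a transverse intersection with $S_{j'}$.

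**Lemma 3.3.** *There are $r,q>0$ such that Brownian motion started at any $\zeta_0\in Z^u$ hits $E$ before leaving $\Omega_r=\{u<r\}$ with probability at least $q$.*

*Proof.* Let $g_r$ be the Green function of $\Omega_r$. If $v$ is continuous up to the boundary and is a difference of bounded subharmonic functions, then
$$\int g_r(\zeta_0,\cdot)\,dd^cv=\mathbb E[v(\text{exit point})]-v(\zeta_0).\tag{7}$$
Consider the positive currents $\mathcal T=r^{-1}\psi_*(g_r(\zeta_0,\cdot)[\Omega_r])$, which are supported in $\{G^-=0\}$. By (7) and (F1), their Fubini–Study mass is $1+O(1/r)$, and $dd^c\mathcal T$ has mass at most $2/r$. By (F3) and compactness, $\mathcal T\to T^-$ as $r\to\infty$, uniformly in $\zeta_0\in Z^u$.

We claim that $\langle\mathcal T,\sigma\,dd^c\Psi\rangle\to\int\sigma\,dd^c\Psi\wedge T^-$, also uniformly. We use an energy estimate as in [DS], computing all pairings on $\Omega_r$.

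Let $\Psi'$ be a smoothing of $\Psi$ by convolution, and put $e=\Psi-\Psi'$, with $|e|\le t\le1$. By (7), the pairings of $\mathcal T$ with $dd^c\Psi$ and $dd^c\Psi'$ are uniformly bounded. The identity $2\,de\wedge d^ce=dd^c(e^2)-2e\,dd^ce$ and (7) then give $\langle\mathcal T,de\wedge d^ce\rangle\le Ct$. Expanding $dd^c(\sigma e)$ and using (7) and Cauchy–Schwarz gives $|\langle\mathcal T,\sigma\,dd^ce\rangle|\le C\sqrt t$. The claim follows.

The limit equals $\int\big(\int_{S_j}\sigma\,dd^cG^-\big)d\rho(j)$. This is positive, because $G^-$ is not harmonic near $p$ on $W^s_{\rm loc}(p)$ and the inner integral is continuous in $j$.

So for a fixed large $r$, the potential $V(\zeta)=\int g_r(\zeta,\cdot)\,d\nu$ has a positive lower bound on $Z^u$. It is bounded above by (7) applied to $\Psi\circ\psi$. A bounded Green potential of a measure on $E$ is at most its supremum times the probability of hitting $E$. ∎

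**Lemma 3.4.** *There is $C$ with the following property. If $v$ is subharmonic, $v\le\Theta^u$ on $\mathbb C$, and $v\le\Theta^u-M$ on $E$ with $M\ge0$, then $v\le\Theta^u+C-qM$ on $\mathbb C$.*

*Proof.* Let $\Omega$ be $\Omega_r$ or $\{u>0\}$. Its complement contains $\bigcup_{k\ge0}\lambda^kY$ for some non-polar compact set $Y$. By scale invariance, Brownian motion has a definite probability of leaving $\Omega$ each time its modulus, once large, grows by the factor $|\lambda|$. So for motion started at $\zeta$, the expected supremum of $\ell$ before the exit time is at most $\ell(\zeta)+C$. This also justifies the optional stopping below.

Start at $\zeta\in Z^u$ and stop on $E\cup\partial\Omega_r$. Lemma 3.3 gives $v(\zeta)\le r+\ell(\zeta)+C-qM$. For $\zeta\notin Z^u$, stop on $Z^u$ and apply this bound to $v-u$, which is subharmonic on $\{u>0\}$ and at most $\ell$. ∎

### 3.3. Proof of Theorem 3.1

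Fix one admissible pair. For a polynomial $P$ of degree at most $k$ in three variables, define the entire functions
$$P^u=(e^u)^kP(\psi,w^u),\qquad P^s=(e^s)^kP(\chi,w^s).$$
For a suitable constant $C_0$, independent of $k$, the seminorm
$$\|P\|=\max\Big(\sup|P^u|e^{-C_0k\Theta^u},\ \sup|P^s|e^{-C_0k\Theta^s}\Big)$$
is finite.

By (G2) and admissibility, $P(\psi,w^u)$ and $P(\chi,w^s)$ satisfy the hypotheses of Lemma 3.2 with $M_n=e^{Ck(n+1)}\|P\|$. Their extension $W_P$ depends linearly on $P$. For $k\ge2$ it satisfies $|W_P|\le e^{Ck\log k}\|P\|$ on the bidisc of radius $2$.

The space of such $P$ has dimension greater than $k^3/6$. So for large $k$ there is $P\ne0$ for which $W_P$ vanishes to order $\lfloor k^{3/2}/2\rfloor$ at the origin. Schwarz's lemma then gives $|W_P|\le e^{-k^{3/2}/4}\|P\|$ on the unit bidisc. By (G3),
$$|P^u|\le\|P\|\exp\big(C_0k\Theta^u-k^{3/2}/4\big)\quad\text{on }E.$$
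Lemma 3.4 and its symmetric version now give
$$\|P\|\le\exp\big(Ck-qk^{3/2}/4\big)\|P\|.$$
For large $k$ this forces $\|P\|=0$. Thus $w^u$ is algebraic over $\mathbb C(\psi)\simeq\mathbb C(X,Y)$.

The field in the theorem is therefore a finite extension of $\mathbb C(X,Y)$ to which $f^*$ extends as an automorphism. The branch locus of the corresponding finite normal cover of $\mathbb C^2$ is $f$-invariant, hence finite by (F1). The complement of a finite subset of $\mathbb C^2$ is simply connected, so the cover has degree one. ∎

### 3.4. A first consequence

**Proposition 3.5.** *There is no invariant holomorphic field $L$ of complex lines along $W^s(p)$ that is transverse to $W^s(p)$ and tangent to $W^u(p)$ at all points of $H$.*

*Proof.* Suppose that $L$ exists. By continuity, $L=E^u$ on $\Lambda_0=\Lambda\cap W^s(p)$, since homoclinic points are dense in $\Lambda_0$ along each stable leaf. We first show that $L$ is uniformly transverse to the local stable manifolds of the points of $\Lambda_0$.

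For $q\in\Lambda_0$, let $\chi_q$ be an affine reparametrization of $\chi$ with $\chi_q(0)=q$ and $|\chi_q'(0)|=1$. By bounded distortion, these maps have uniformly bounded geometry on a small disc $|t|\le r$. Let $e_q$ be a unit unstable vector. Write the line $L$ at $\chi_q(t)$ as the span of $e_q+s_q(t)\chi_q'(t)$.

For $q'=\tilde f^nq$ we have $\tilde f^n\chi_q(t)=\chi_{q'}(\gamma t)$, where $|\gamma|\le C\theta_0^n$ and $\theta_0<1$. Write $\|\cdot\|_r$ for the supremum on $|t|\le r$. Invariance gives
$$\|s_q\|_r\le C_1^n(1+\|s_{q'}\|_{|\gamma|r}).$$
Choose $k$ with $C_1\theta_0^k<1$. Changing distant past symbols of $q$ produces $k$ points of $\Lambda_0$ in the disc of $\chi_q$, separated uniformly in $q$. At their images $L=E^u$, so $s_{q'}$ is uniformly bounded there. Hermite interpolation gives
$$\|s_{q'}\|_{|\gamma|r}\le C_k(1+|\gamma|^k\|s_{q'}\|_r).$$
For a fixed large $n$ we conclude that $\|s_q\|_r\le C+\frac12\|s_{\tilde f^nq}\|_r$. The orbit of $q$ converges to $p$ along $W^s(p)$, so these norms are bounded along it. Iterating gives $\|s_q\|_r\le2C$, which is the uniform transversality.

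Let $V(\zeta)$ span $L$ at $\chi(\zeta)$, normalized by $\omega(V,\chi')=1$. Then
$$Df\,V(\zeta)=\lambda V(\mu\zeta),\qquad Df\,\psi'(\zeta)=\lambda\psi'(\lambda\zeta).$$
By (5), $V$ and $\psi'$ are temperate. The same equations show that their norms are at least $(2+|\zeta|)^{-C}$ when the base point lies in a bounded set.

Use linear coordinates whose axes are $E^u(p)$ and $E^s(p)$. On the horseshoe leaves near $p$, the first components of $\psi'$ and $V$ are comparable to their norms. Hence $(\psi_2'/\psi_1',\,V_2/V_1)$ is admissible. The substitution $\zeta\mapsto\lambda\zeta$ acts on the slope by a Möbius map with coefficients in $\mathbb C[\psi]$.

By Theorem 3.1, the slope of $W^u(p)$ is a rational function. It defines an invariant algebraic foliation, contradicting (F4). ∎

## 4. The non-linearity theorem

**Theorem 4.1.** *If $D$ is real on $H$, then neither $X^u$ nor $X^s$ is planar.*

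Throughout this section, suppose that $D$ is real and that at least one of the two sets is planar.

For $A\in H^s$ and $B\in H^u$, write $\eta=\eta(A)$ and $\xi=\xi(B)$. Expand the branches at $A$ and $B$ as
$$\alpha(x)=\eta+\sum_{k\ge1}\alpha_kx^k,\qquad\beta(y)=\xi+\sum_{k\ge1}\beta_ky^k.$$
Define $a(x)=\sum_{k\ge1}a_kx^k$ and $b(y)=\sum_{k\ge1}b_ky^k$ by writing, along these branches,
$$\psi'=D(A)e^{a(x)}(1,\alpha'(x)),\qquad\chi'=D(B)e^{b(y)}(\beta'(y),1).$$
Thus $\eta,\alpha_k,a_k$ are functions on $H^s$, and $\xi,\beta_k,b_k$ are functions on $H^u$. Put $\mathcal P=\mathbb C[\eta,\bar\eta]$ and $\mathcal Q=\mathbb C[\xi,\bar\xi]$.

### 4.1. Differentiating on the homoclinic set

Assume that $X^s$ is planar. Given $z\in H^s$, choose $M$ with $B=f^{-M}z\in H^u$. The points $z'=f^{M+N}z_N(A,B)$ tend to $z$ along the $y$-axis. By (3), as $A$ varies, their directions of approach span $\mathbb C$ over $\mathbb R$.

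Call a function $G$ on $H^s$ *differentiable* if at each $z$, along all these sequences,
$$G(z')-G(z)=\partial G(z)\,\Delta\eta+\bar\partial G(z)\,\overline{\Delta\eta}+o(\Delta\eta),\qquad \Delta\eta=\eta(z')-\eta(z).$$
The two derivatives are unique and obey the usual rules. In particular, if $G$ is real, then $\partial G=\overline{\bar\partial G}$. If a polynomial in $\eta,\bar\eta$ vanishes on $H^s$, so do all its derivatives, and it is the zero polynomial.

The functions $\alpha_k$ are differentiable. Coefficientwise in $x$,
$$\partial\alpha(x)=e^{-a(x)},\qquad\bar\partial\alpha(x)=0.\tag{8}$$
Indeed, $f^M$ maps the lines $y=s$ near $B$ to graphs $y=\alpha_{(s)}(x)$ that depend holomorphically on $s$. The Jacobian of $f^M$ is constant, and it equals $\partial_s\alpha_{(s)}$ times the $x$-derivative of the first component of $f^M$. So $\partial_s\alpha_{(s)}|_{s=0}$ is proportional to $e^{-a(x)}$. The branch at $z'$ is the image of a graph $y=\delta\eta(A)+o(\delta)$, and (8) follows.

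The symmetric statements hold on $H^u$ when $X^u$ is planar.

### 4.2. The expansion of $D$

Treat $\varepsilon,\delta$ as independent small variables. Solve $x=\varepsilon\beta(\delta y)$, $y=\alpha(x)$, and put
$$F(\varepsilon,\delta)=a(x)+b(\delta y)+\log\big(1-\varepsilon\delta\,\alpha'(x)\beta'(\delta y)\big)=\sum F_{kl}\varepsilon^k\delta^l.$$
We have $D(z_N)=\omega(\varepsilon Df^N\psi',\chi')$, evaluated at $f^Nz_N$. If $f$ were linear in the chart, $\varepsilon Df^N$ would be $\operatorname{diag}(1,\varepsilon\delta)$, and $D(z_N)$ would equal $D(A)D(B)e^F$. In general (1) gives
$$\log\frac{D(z_N)}{D(A)D(B)}=F(\lambda^{-N},\mu^N)+\mathrm{Err}_N.\tag{9}$$
In case (L), $\mathrm{Err}_N=O(N\theta^{nN})$. In case (R), (2) gives
$$\mathrm{Err}_N=(i+1)\kappa N\varepsilon^i\xi^i\eta^j+o(N\varepsilon^i).$$
The main term comes from the upper left entry $\partial_x(x(1+e_1))$ of $\varepsilon Df^N$. Every other first-order error carries an extra factor $\varepsilon$ or $\delta$.

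The left side of (9) is real. Write $|\mu|=|\lambda|^{-\tau}$ and give $\varepsilon^k\delta^l$ the *weight* $k+\tau l$. We use the following principle.

**(W)** *Suppose that a convergent series $G$ satisfies $\operatorname{Im}G(\lambda^{-N},\mu^N)=O(N|\lambda|^{-w_0N})$. Then each weighted homogeneous part of weight less than $w_0$ is real for all $N\geq 0$. In particular, the sum of its coefficients is real.*

This follows by induction on the weight, since a trigonometric polynomial in $N$ that tends to zero vanishes identically.

In case (R), apply (W) with $w_0=i$. The remaining terms of $F$ are $O(\varepsilon^i)$. Letting $N\to\infty$ with $\varepsilon/|\varepsilon|\to1$, we find that $\kappa\xi^i\eta^j$ is real for all $A,B$. This is a non-trivial polynomial relation on a planar set, which §4.1 excludes.

So (L) holds. Fix a chart with $n$ very large. For all the weights $w$ used below, we then have
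$$\sum_{k+\tau l=w}F_{kl}(A,B)\in\mathbb R.\tag{$E_w$}$$
In this chart, for $k=1,2$,
$$\alpha_k\circ f=\mu\lambda^{-k}\alpha_k,\qquad a_k\circ f=\lambda^{-k}a_k.\tag{10}$$

Direct differentiation gives
$$F(\varepsilon,0)=a(\varepsilon\xi),\qquad \partial_\delta F(\varepsilon,0)=b_1\alpha(\varepsilon\xi)+\varepsilon\beta_1\,(a'\alpha-\alpha')(\varepsilon\xi),$$
together with the symmetric formulas. Hence
$$F_{k0}=a_k\xi^k,\qquad F_{0l}=b_l\eta^l,\qquad F_{11}=(a_1\eta-\alpha_1)\beta_1+\alpha_1b_1\xi.$$
If $a_1=b_1=0$, then also
$$F_{1l}=\alpha_1\eta^{l-1}\,[y^{l-1}](b'\beta-\beta'),\qquad F_{21}=2(a_2\eta-\alpha_2)\xi\beta_1,\tag{11}$$
where $[y^{l-1}]$ denotes a Taylor coefficient.

### 4.3. Both sets are planar

First, *$\alpha_1$ is not of the form $c\eta^k$ with $c\in\mathbb C$ and $k\ge0$.* Otherwise, by (10), the lines of slope $cy^k$ along the $y$-axis would form an invariant field. Extending it along $W^s(p)$ by the dynamics would contradict Proposition 3.5. The symmetric statement holds for $\beta_1$.

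Suppose that only one of the two sets is planar. By symmetry and rescaling, we may assume that $X^u$ is planar and $X^s\subset\mathbb R$. Up to an error $O(N\theta^{nN})$, the real number $D(B)\,(\eta(f^Nz_N)-\eta(B))$ equals
$$\int_0^{\delta y}e^{-b(t)}dt,$$
with $y$ as in the definition of $F$. The coefficients of weight $1+\tau$ in this series sum to $\alpha_1\xi+c(B)\eta^k$, where the second term occurs only if $k\tau=1+\tau$.

By (W), this sum is real. Choose two points $B$ with $\mathbb R$-independent values of $\xi$. Since $\eta$ is real, we obtain $\alpha_1=c\eta^k$, a contradiction. So both sets are planar.

We next show:
$$1,\alpha_1\text{ are independent over }\mathcal P,\qquad 1,\beta_1\text{ are independent over }\mathcal Q.\tag{12}$$
Suppose $Q\alpha_1=P$, with $P,Q\in\mathcal P$ and $Q\ne0$ of minimal degree. Applying $\bar\partial$ and (8) shows that $Q$ and $P$ are holomorphic. By (10), the rational function $r=P/Q$ satisfies $r(\mu\eta)=\mu\lambda^{-1}r(\eta)$. So $r=c\eta^k$ with $k\ge2$, possibly with $c=0$. Then $\alpha_1=c\eta^k$ for small $\eta$, and on all of $H^s$ by (10). This was just excluded.

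### 4.4. The second derivatives are polynomial

A *real functional* $\langle\cdot\rangle$ is a linear form on all complex functions on $H^s$, or on $H^u$, that commutes with conjugation. A function belongs to a conjugation-stable subspace exactly when every real functional killing the subspace kills the function.

Let $l=1/\tau$ if this is an integer. Otherwise all terms involving $l$ below are absent.

**Step 1.** By $(E_1)$, the sum $a_1\xi+b_l\eta^l$ is real. Using two independent values of $\xi$, we get
$$a_1=c\eta^l+c'\bar\eta^l.$$
Symmetrically, $b_1\in\mathcal Q$, and $b_1=0$ unless $\tau$ is an integer.

**Step 2: $c'=0$.** By (12), there is a real functional in $B$ that kills $\mathcal Q$ and has $t=\langle\beta_1\rangle\ne0$. Apply it to $(E_{1+\tau})$. For some constant $t'$, the function
$$G=t(a_1\eta-\alpha_1)+t'\eta^{l+1}$$
is real. Since $\partial\alpha_1=-a_1$, the identity $\partial G=\overline{\bar\partial G}$ reads
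$$\big((l+2)tc+(l+1)t'\big)\eta^l+2tc'\bar\eta^l=l\,\overline{tc'}\,\bar\eta\,\eta^{l-1}.\tag{13}$$
For $l\ge2$ this gives $c'=0$ at once. For $l=1$ it gives $2tc'=\overline{tc'}$, so again $c'=0$.

**Step 3: we may assume $a_1=b_1=0$.** For this step, assume by symmetry that $\tau\le1$. If $c\ne0$, then (10) gives $\lambda\mu^l=1$. The field $xy^l((l+1)x\partial_x-2y\partial_y)$ is then divergence-free and commutes with $\operatorname{diag}(\lambda,\mu)$.

Changing the chart by its time-$s$ flow preserves (L) and adds $2s(l+1)\eta^l$ to $a_1$. So we can arrange $a_1=0$. Steps 1 and 2 remain valid in the new chart. If $\tau<1$, then $b_1=0$ by Step 1. If $\tau=1$, then $b_1\eta$ is always real, so again $b_1=0$.

Now (13) gives $t'=0$. Therefore *$\alpha_1$ is a constant multiple of a real function*, and symmetrically so is $\beta_1$. In particular, $\mathcal R=\mathcal P+\mathcal P\alpha_1$ is stable under conjugation.

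**Step 4: $a_2\in\mathcal P$.** For $j\le l$, the relation $(E_{j\tau})$ says that $b_j\eta^j$ is real, so $b_j=0$. By (11), $F_{1l}=-l\alpha_1\eta^{l-1}\beta_l$. By the symmetric form of (8), $\partial\beta_l=\bar\partial\beta_l=0$.

Apply to $(E_2)$ any real functional in $A$ that kills $\mathcal P$. It shows that $\langle a_2\rangle\xi^2+\text{const}\cdot\beta_l$ is real on $H^u$. Differentiating gives $\langle a_2\rangle=0$. Hence $a_2\in\mathcal P$.

**Step 5: $\alpha_2\in\mathbb C[\eta]$.** Apply to $(E_{2+\tau})$ any real functional in $A$ that kills $\mathcal R$. By (11), it kills all terms with first index $0$ or $1$. Terms with second index $0$ give elements of $\mathcal Q$. The only other term is $F_{21}$, so
$$\operatorname{Im}\big(\langle\alpha_2\rangle\,\xi\beta_1\big)\in\mathcal Q.$$
Since $\beta_1$ is a constant multiple of a real function, (12) forces $\langle\alpha_2\rangle=0$. Thus $\alpha_2=P_0+P_1\alpha_1$ with $P_0,P_1\in\mathcal P$.

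Applying $\bar\partial$ and (12) shows that $P_0$ and $P_1$ are holomorphic. Applying $\partial$ gives $-a_2=P_0'+P_1'\alpha_1$, so $P_1$ is constant by Step 4 and (12). Finally, (10) and (12) give $P_1=0$. So
$$\alpha_2=P_0(\eta),\qquad P_0(\mu\eta)=\mu\lambda^{-2}P_0(\eta).\tag{14}$$
Symmetrically, $\beta_2=Q_0(\xi)$.

### 4.5. An invariant connection

Define a connection on $T\mathbb C^2$ at the points of the $y$-axis by $\Gamma^y_{xx}=-2P_0(y)$, with all other Christoffel symbols zero. It is torsion-free and preserves $\omega$. It is invariant, by (14) and because $f$ is linear to second order along the axis. Extend it along $W^s(p)$ by the dynamics.

Since $a_1=0$ and $\alpha_2=P_0(\eta)$, both $\psi$ and $\chi$ have zero covariant acceleration at every point of $H\cup\{p\}$. Symmetrically, $\Gamma^x_{yy}=-2Q_0(x)$ gives a connection along $W^u(p)$ with the same properties.

At a point of $H\cup\{p\}$, let $S$ be the difference of the two connections. The form $\omega(S(\cdot,\cdot),\cdot)$ is totally symmetric, and $S(\psi',\psi')=S(\chi',\chi')=0$. Hence $S=0$.

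In the standard coordinates, the Christoffel symbols satisfy invertible equations of the form (5). By Theorem 3.1 they are rational. So $f$ preserves a rational connection. Its polar curve is invariant, hence empty by (F1).

The curvature of this connection is $\omega\otimes S_0$, where $S_0$ is a trace-free polynomial matrix. The polynomial $\det S_0$ is invariant up to a scalar, so it is constant by (F1).

If $S_0\not\equiv0$, its eigendirections give an algebraic foliation invariant under $f^2$. If $S_0\equiv0$, the parallel vector fields on $\mathbb C^2$ form a two-dimensional space, and an eigenvector of $f_*$ in this space gives an invariant holomorphic foliation. Both cases contradict (F4). This proves Theorem 4.1. ∎

Combining the theorem with (F2) and (F5), we obtain:
$$\text{if }D\text{ is real, then }Z^u\text{ and }Z^s\text{ lie in real lines through }0.\tag{15}$$

## 5. Proofs of Theorems B and C

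**Lemma 5.1.** *Let $h:K_f\to K_g$ be a topological conjugacy such that $h(p)$ is a saddle, with parametrizations $\psi_g,\chi_g$. Suppose that for some $a,b\in\mathbb C^*$,*
$$h\psi(\zeta)=\psi_g(a\zeta)\ \text{ on }Z^u,\qquad h\chi(\zeta)=\chi_g(b\zeta)\ \text{ on }Z^s.$$
*Then $h$ agrees on $J^*$ with a polynomial automorphism conjugating $f$ to $g$.*

*Proof.* The maps have the same entropy, and the hypothesis gives the same multipliers at $p$ and $h(p)$. So $u_1(\zeta)=G_g^+\psi_g(a\zeta)$ has zero set $Z^u$ and satisfies $u_1(\lambda\zeta)=d\,u_1(\zeta)$.

The function $v_t=\max(u_1-tu,0)$ is subharmonic, since it vanishes on $Z^u$ and $u$ is harmonic elsewhere. By homogeneity,
$$\max_{|\zeta|\le2}v_t\le C\max_{|\zeta|\le1}v_t,$$
with $C$ independent of $t$. The area of $\{v_t>0\}\cap\{|\zeta|\le2\}$ tends to $0$ as $t\to\infty$. The sub-mean value inequality therefore forces $v_t\equiv0$ for large $t$.

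Thus $\psi_g(a\zeta)$ is temperate, and symmetrically so is $\chi_g(b\zeta)$. The two functions agree at homoclinic points and at $p$. Theorem 3.1 gives a rational map $\Pi$ with $\Pi\psi(\zeta)=\psi_g(a\zeta)$, and hence $\Pi f=g\Pi$.

The polar curve of $\Pi$ is invariant, so $\Pi$ is polynomial. The same argument for $h^{-1}$ gives a polynomial inverse. We have $\Pi=h$ on $H$, and therefore on $J^*$. If we passed to an iterate to fix $p$, the conjugacy equation for the original maps holds on $J^*$, and hence everywhere. ∎

**Proof of Theorem B.** Let $V^u$ be the real span of $Z^u$. Apply $hf=gh$ at the points $\psi(\lambda^{-n}\zeta)$, with $\zeta\in Z^u$, along a sequence with $(\lambda/|\lambda|)^n\to1$. This gives $T\,Df_p=Dg_{h(p)}T$ on $V^u\psi'(0)$. The symmetric identity holds on the stable side.

So $h(p)$ is a saddle; call its unstable multiplier $\lambda'$. The map $T$ induces an injective $\mathbb R$-linear map $L_u:V^u\to\mathbb C$ with $L_u\lambda=\lambda'L_u$. For $\zeta\in Z^u$,
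$$\psi_g^{-1}h\psi(\zeta)=\lambda'^n\,\psi_g^{-1}h\psi(\lambda^{-n}\zeta)\longrightarrow L_u\zeta.$$
Thus $h\psi=\psi_gL_u$ on $Z^u$. Symmetrically, $h\chi=\chi_gL_s$ on $Z^s$.

If $D$ is real, then by (15) the maps $L_u,L_s$ are defined on real lines. They are restrictions of complex linear maps, and Lemma 5.1 applies.

Otherwise, fix a homoclinic orbit with $D\notin\mathbb R$. By (4), both $X^u$ and $X^s$ are planar. Let $D'$ be the value of the same determinant on the image orbit under $h$; a priori it could be zero.

Take $A$ in the fixed orbit and any $B\in H^u$, both close to $p$. The orbit segment from $hz_N$ to $g^Nhz_N$ stays in an adapted chart for $g$. So the $x$-coordinate of $hz_N$ is asymptotic to $\lambda'^{-N}L_u\xi(B)=L_u(\varepsilon\xi(B))$. By (3), it also equals $D'L_u(\varepsilon\xi(B)/D)+o(\varepsilon)$.

Since $X^u$ is planar, it follows that $L_u(Dt)=D'L_u(t)$ for all $t\in\mathbb C$. Symmetrically, $L_s(Dt)=D'L_s(t)$. As $D\notin\mathbb R$, there are two possibilities. Either $D'=D$ and both maps are complex linear, or $D'=\bar D$ and both are antilinear. Apply Lemma 5.1 to $(g,h)$ or $(\bar g,\bar h)$, respectively. ∎

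**Proof of the Corollary.** The map $h=\Phi_g^{-1}\Phi_f$ is a topological conjugacy. At each of the two given points, four of the observations form a $C^1$ chart. So $h$ and $h^{-1}$ are locally restrictions of $C^1$ maps. The derivative of $h$ is therefore injective on the span of the tangent directions of $K_f$ at $p$. Extend it from that span to an invertible map $T$, and apply Theorem B. ∎

**Proof of Theorem C.** Condition 3 clearly implies 1 and 4. We show that each of 1, 2 and 4 makes $D$ real, and that reality of $D$ implies 2 and 3.

*Assume 1.* Let $z\in H^s$ and $B=f^{-M}z\in H^u$. By (1), the equation $f^{M+N}(\varepsilon x,y)=(\varepsilon x,y)$ converges to $f^M(x,0)=(0,y)$. By transversality, the limit equation has the non-degenerate solution $(\xi(B),\eta(z))$.

So $f^{M+N}$ has fixed points at which $\varepsilon Df^{M+N}\to Df^M_B\operatorname{diag}(1,0)$. This limit has trace $\lambda^MD(z)$, and the determinant of $Df^{M+N}$ is $(\lambda\mu)^{M+N}$. Hence these points are saddles, with unstable eigenvalue asymptotic to $\lambda^{M+N}D(z)$. These eigenvalues and $\lambda$ are real, so $D(z)$ is real.

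*Assume 2.* Then $D$ is real by (4).

*Assume 4.* The traces on $K$ of zero sets of real-analytic functions on $\mathbb C^2$ are closed under finite intersection and satisfy the descending chain condition [Fr]. Inside the given zero set, choose a minimal such trace $Y$ of positive measure.

By recurrence, $m(Y\cap f^{-n}Y)>0$ for some $n\geq1$. So $Y\subset f^{-n}Y$ by minimality. Mixing gives $m(Y)=1$, and therefore $Y\supset J^*$.

If $D$ were not real, (3) and (4) would show that the tangent directions of $H$ span $\mathbb R^4$ at each of its points. Any smooth function vanishing on $H$ would then have all its derivatives vanishing on $H$. So the given analytic function would be zero, a contradiction.

*Finally, assume that $D$ is real.* Then (15) gives condition 2. It also shows that Lemma 5.1 applies to $g=\bar f$ and $h(z)=\bar z$. We obtain a polynomial automorphism $\Pi$ such that $\iota(z)=\overline{\Pi(z)}$ fixes $J^*$ pointwise.

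By Zariski density, $\iota$ is an involution commuting with $f$. The affine plane has no non-trivial real forms [Ka], so $\iota$ is standard complex conjugation in suitable polynomial coordinates. This is condition 3. ∎

## 6. Proof of Theorem A

Suppose that the entropy of $\Phi_*m$ is less than $\log d$. For $z\in J^*$ put
$$N_z=\bigcap_{j\in\mathbb Z}\ker d(\varphi\circ f^j)_z.$$
These real subspaces form a closed invariant subset of the tangent bundle over $J^*$.

**Claim.** *For $m$-almost every $z$, the space $N_z\cap T\Sigma$ contains a non-zero vector of $E^u(z)$ and a non-zero vector of $E^s(z)$.*

Since $m$ is hyperbolic, there is a generating partition $\mathcal A$ of finite entropy such that the atoms of $\mathcal A^-=\bigvee_{n\ge0}f^n\mathcal A$ lie in unstable manifolds [LY, §2.4]. Let $\mathcal B$ be the invariant $\sigma$-algebra generated by the functions $\varphi\circ f^j$, $j\in\mathbb Z$.

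By the Abramov–Rokhlin formula, the lost entropy is the conditional entropy of $\mathcal A$ given $f\mathcal A^-\vee\mathcal B$. Since it is positive, every set of full measure contains distinct points $z,z'\in J^*$ on one unstable manifold with $\varphi(f^jz)=\varphi(f^jz')$ for all $j\in\mathbb Z$.

Take $z$ typical. For almost every $z_0$, there are $n_k\to\infty$ such that $f^{-n_k}z\to z_0$ within one Pesin block. The unit secants from $f^{-n_k}z$ to $f^{-n_k}z'$ then subconverge to a vector in $E^u(z_0)\cap T\Sigma$. Each $C^1$ function $\varphi\circ f^j$ takes equal values at the two ends of these secants, so the limit lies in $N_{z_0}$. The same argument for $f^{-1}$ proves the claim.

If $f$ is of real type, the claim gives $d\varphi|_{T\Sigma}=0$ on $J^*$, contrary to the hypothesis.

Suppose that $f$ is not of real type. By hypothesis, the minimum of $\dim N_z$ is at most $3$. It is attained on an invariant, relatively open set $O\subset J^*$, on which $N$ is continuous.

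By Katok's closing lemma [Kat], a typical point of $O$, together with its splitting, is approximated by saddles $p\in O$. At such a saddle, invariance gives
$$N_p=(N_p\cap E^u)\oplus(N_p\cap E^s).$$
By the claim and continuity, we may choose $p$ with both summands non-zero. One of them is then a real line. By symmetry, assume $N_p\cap E^u=\mathbb R\,t\psi'(0)$ with $t\in\mathbb C^*$. Pass to an iterate fixing $p$, keeping the same spaces $N_z$. Its multiplier $\lambda$ is real.

Let $z\in H$. Then $z\in O$, and $N_{f^{-n}z}\to N_p$. Under backward iteration, the subspace $N_z\cap TW^u(p)$ stays tangent to $W^u(p)$. It is constant in the parameter of $\psi$, because $\lambda$ is real. Any complement of it in $N_z$ approaches $E^s(p)$. Therefore
$$N_z\cap TW^u(p)=\mathbb R\,t\psi'(\xi(z)).$$
Under forward iteration,
$$\lambda^{-n}Df^n\big(t\psi'(\xi(z))\big)\longrightarrow tD(z)\psi'(0).$$
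This limit lies in $N_p$, so $D(z)$ is real. By Section 5, $f$ is of real type, a contradiction.

Thus $\Phi_*m$ has entropy $\log d$. The reduced system is a factor of $f|_K$, so this value is maximal. Any maximal measure of the factor lifts to an invariant measure on $K$ of entropy at least $\log d$, and the lift must be $m$. This proves uniqueness.

Finally, let $\varphi$ be real-analytic. By (3), (4) and Section 5, the tangent directions of $H$ span $T\Sigma$ at each point of $H$. If $d\varphi|_{T\Sigma}$ vanishes on $J^*$, then all derivatives of $\varphi|_\Sigma$ vanish on $H$, so $\varphi|_\Sigma$ is constant. Conversely, if $\varphi|_\Sigma$ is constant, then $\Phi_*m$ is a point mass. ∎
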